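\documentclass[twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\bar\partial}
\newcommand{\Lv}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Mergelyan approximation on domains of finite type]{H\"older estimates for the $\db$-equation with cut-off holomorphic data and application to Mergelyan approximation on pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

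\begin{abstract}
Uniform approximation of holomorphic functions up to the boundary is classically deduced from sup-norm estimates for the $\db$-equation. These estimates are now known to fail on some pseudoconvex domains of finite type. We show that, on every such domain, they hold with a H\"older gain for data $F\db\chi$, where $\chi$ is a fixed cut-off function and $F$ is bounded and holomorphic. No support function is used. We construct a representation formula with a smoothing remainder and, following an idea of Charpentier, Dupain and Mounkaila, remove the remainder by Kohn's $L^2$ theory.

As an application we prove Mergelyan's theorem for all smooth bounded pseudoconvex domains of finite type in $\C^n$.
\end{abstract}

\keywords{finite type, $\db$-equation, Mergelyan property}
\subjclass[2020]{32E30, 32T25, 32W05}

\maketitle

\section{Introduction}

For a bounded open set $\Omega\subset\C^n$, let $A(\Omega)$ be the algebra of functions continuous on $\overline\Omega$ and holomorphic in $\Omega$, $A^p(\Omega)$ the space of holomorphic functions in $L^p(\Omega)$, and $\mathcal O(\overline\Omega)$ the space of functions holomorphic near $\overline\Omega$. One says that $\Omega$ has the \emph{Mergelyan property} if $\mathcal O(\overline\Omega)$ is dense in $A(\Omega)$.

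Strictly pseudoconvex domains have this property, by work of G. M. Henkin, I. Lieb and N. Kerzman (\cite{Hen,Lieb,Ker}). K. Diederich and J. E. Forn\ae ss found a smooth pseudoconvex domain, of infinite type, which does not (\cite{DF76}). J. E. Forn\ae ss and A. Nagel proved it in 1977 when a holomorphic vector field is transverse to the boundary near the weakly pseudoconvex points, which covers real analytic pseudoconvex boundaries in $\C^2$ (\cite{FN}, see also \cite{BR} and the survey \cite{FFW}). For $n\ge3$ the question has, to our knowledge, remained open for domains of finite type, even with real analytic boundary. Our main result answers it:

\begin{thm}\label{main}
Let $\Omega$ be a bounded pseudoconvex domain of finite type in $\C^n$, $n\geq2$, with $\mathcal C^\infty$ boundary. Then:
\begin{enumerate}
\item $\mathcal O(\overline\Omega)$ is dense in $A(\Omega)$ for the uniform norm;
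\item $\mathcal O(\overline\Omega)$ is dense in $A^p(\Omega)$ for $1\le p<\infty$;
\item every $f\in H^\infty(\Omega)$ is a locally uniform limit of functions $f_k\in\mathcal O(\overline\Omega)$ with $\sup_\Omega|f_k|\le C\sup_\Omega|f|$, where $C$ depends only on $\Omega$.
\end{enumerate}
\end{thm}

The proof has three steps. First we stratify the boundary, with \L ojasiewicz inequalities between the strata. The boundary is only $\mathcal C^\infty$, so these inequalities are proved in a space of Taylor polynomials. Next we use them to construct almost holomorphic cut-off functions on the graph of the complex Gauss map. Finally we turn these functions into operators and obtain the following estimates:

\begin{thm}\label{dbar}
Let $\Omega$ be as in Theorem \ref{main}. There exists $\gamma>0$ with the following property. For every open set $U\subset\C^n$ and every $\chi\in\mathcal C_c^\infty(U)$ there is a linear operator $R$ on $A^1(\Omega\cap U)$ such that $\db RF=F\db\chi$ in $\Omega$ and
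\[
\|RF\|_{\mathcal C^\gamma(\overline\Omega)}\le C\|F\|_{L^\infty(\Omega\cap U)},\qquad
\|RF\|_{L^p(\Omega)}\le C\|F\|_{L^p(\Omega\cap U)},\quad 1\le p\le\infty,
\]
with $C$ depending only on $\Omega$, $U$ and $\chi$.
\end{thm}

The map $F\mapsto\chi F-RF$ thus plays the role of Vitushkin's localization operator in one variable.

\section{Solutions of the equation $\db u=F\db\chi$ for domains of finite type}\label{sec2}

We fix a smooth bounded pseudoconvex domain $\Omega$ and a defining function $\rho\in\mathcal C^\infty(\C^n)$, positive outside $\overline\Omega$.

\begin{defn}
$\Omega$ is of finite type if there is an integer $\Delta$ such that
\[
\ord(\rho\circ\phi)\le\Delta\ord(\phi-\phi(0))
\]
for every nonconstant germ of holomorphic curve $\phi$ with $\phi(0)\in\partial\Omega$.
\end{defn}

By \cite{DA} it is equivalent to let $\Delta$ depend on the point, and the condition holds when $\partial\Omega$ is real analytic (\cite{DF78,DA}). We assume it from now on.

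For a real function $u$ we write $\Lv_u(z;\xi,\xi')=\sum u_{i\bar j}(z)\xi_i\overline{\xi'_j}$ and $\Lv_u(z;\xi)=\Lv_u(z;\xi,\xi)$. Projecting $z$ on $\partial\Omega$ and $\xi$ on the complex tangent space, one gets from pseudoconvexity
\begin{equation}\label{levi}
\Lv_\rho(z;\xi)\ge-C\left(|\rho(z)|\,|\xi|^2+|\partial\rho(z)\xi|\,|\xi|\right),\qquad \dist(z,\Omega)\le1,\ \xi\in\C^n.
\end{equation}

We call a ball $B$ centered on $\partial\Omega$ \emph{admissible} if there is a unit vector $e$ with $\re(\partial\rho(z)e)>0$ on the closure of the doubled ball $2B$. All small balls centered on $\partial\Omega$ are admissible. In this Section we prove a local and more precise form of Theorem \ref{dbar}:

\begin{thm}\label{local}
There exists $\gamma\in(0,1)$ with the following property. Let $B$ be an admissible ball, $\chi\in\mathcal C_c^\infty(B)$ and $s\ge1$ an integer. Then there are an integer $s'\ge s$ and a linear operator $R$ on $A^1(\Omega\cap2B)$ such that $\db RF=F\db\chi$ in $\Omega$ and:
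\begin{enumerate}
\item $\|RF\|_{L^p(\Omega)}\lesssim\|F\|_{L^p(\Omega\cap 2B)}$ for $1\le p\le\infty$;
\item $\|RF\|_{\mathcal C^\gamma(\overline\Omega)}\lesssim\|F\|_{L^\infty(\Omega\cap 2B)}$;
\item $RF$ is $\mathcal C^s$ up to the boundary near $z_0\in\overline\Omega$ if $z_0\notin\supp\db\chi$, or if $F$ is $\mathcal C^{s'}$ up to the boundary near $z_0$.
\end{enumerate}
\end{thm}

H\"older estimates for arbitrary bounded $\db$-closed data are known for strictly pseudoconvex domains (\cite{Ker}), for finite type in $\C^2$ (\cite{FK}), and for convex and lineally convex domains of finite type (\cite{DFF,DFi}). S. Cho proved approximation theorems on domains of finite type in those norms for which $\db$-estimates are available (\cite{Cho}). This route cannot lead to Theorem \ref{main}: for every $n\ge3$, Y.-H. Du has recently constructed a bounded pseudoconvex domain with real analytic boundary and a $\db$-closed form, continuous on its closure, which has no bounded primitive (\cite{Du}). We must therefore use the special form of the data.

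Our starting point is the method of Ph. Charpentier, Y. Dupain and M. Mounkaila (\cite{CDM}). On lineally convex domains they do not ask their kernel to solve the equation. They accept a remainder all of whose Sobolev norms are controlled by the $L^1$ norm of the data, and they remove it with Kohn's theorem \cite{Kohn73}. In the same way we look for a formula
\[
F\db\chi=\db R_0F+PF,
\]
where $R_0$ is explicit and $P$ is smoothing. Their kernel comes from a local holomorphic support function, which we do not have. Instead we correct $\chi F$ by terms containing complex tangential derivatives of $F$. The coefficients are the Taylor coefficients of an extension of $\chi$ near the graph of the Gauss map. Since a smoothing remainder is allowed, this extension need not be holomorphic. At the scale $t$, it suffices that its $\db$ be a high power of $t$ on a neighborhood of width $t^{1/4}$.

\subsection{Geometry and almost holomorphic cut-off functions}

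\subsubsection{Geometry of the Gauss map}

For a smooth map $h$ from $\C^n$ to a real Euclidean space and $z\in\partial\Omega$, put
\begin{equation}\label{mu}
\mu(h)(z)=\min\left\{\Lv_\rho(z;\xi)+|\partial h(z)\xi|\ :\ \partial\rho(z)\xi=0,\ |\xi|=1\right\}.
\end{equation}
The next Proposition is proved in Section \ref{sec3}, independently of the rest of the present Section.

\begin{prop}\label{strat}
There are an integer $\Lambda\ge1$ and smooth maps $h_0,\dots,h_m$ from $\C^n$ to real Euclidean spaces, with $h_0\equiv0$ and $h_m\equiv1$, such that
\[
|h_{k+1}|^\Lambda\lesssim|h_k|+\mu(h_k)\quad\text{on }\partial\Omega,\qquad 0\le k<m.
\]
\end{prop}

Let $B$ be admissible. After a unitary change of coordinates, $e$ is the last vector of the canonical basis $(e_j)$. On $2B$ we set, for $j<n$,
\[
q_j=\rho_j/\rho_n,\qquad v_j=e_j-q_je_n,
\]
where $\rho_j=\partial\rho/\partial z_j$. The vectors $v_j(z)$ form a basis of $\ker\partial\rho(z)$. Let $N=2n-1$, write $x=(z,\eta)\in\C^n\times\C^{n-1}=\C^N$, and define
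\[
\Sigma=\left\{(z,q(z)):z\in\partial\Omega\cap\overline B\right\}.
\]
S. Webster observed that this graph is totally real over strictly pseudoconvex points (\cite{Web}). The following Lemma is a substitute for this fact.

\begin{lem}\label{lift}
There are integers $l$ and $\Lambda'$, depending only on $\Omega$, and smooth maps $g_1,\dots,g_l$ from $2B\times\C^{n-1}$ to $\mathbb R^N$ such that the determinants $D_i=\det(\partial g_i/\partial\bar x)$ satisfy, on $\Sigma$,
\[
|g_i|^{\Lambda'}\lesssim\sum_{j<i}|D_j|\quad(1\le i\le l),\qquad 1\lesssim\sum_{j\le l}|D_j|.
\]
\end{lem}

\begin{proof}
Let $\mathbf g_k=(\rho,\re(\eta-q),\im(\eta-q),h_k)$, so that $|\mathbf g_k|=|h_k|$ on $\Sigma$. At a point of $\Sigma$, let $\nu$ be the least singular value of $\partial\mathbf g_k$, attained at the unit vector $(\xi,\theta)$.

We claim that $\mu(h_k)\lesssim\nu$, and we may suppose $\nu$ small. The quantities $\partial\rho\,\xi$, $\theta-\partial q\,\xi$, $\partial\bar q\,\xi$ and $\partial h_k\,\xi$ are $O(\nu)$. Hence $|\xi|\gtrsim1$, and $\xi$ is within $O(\nu)$ of its projection $\xi'$ on $\ker\partial\rho$. Moreover
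\[
\Lv_\rho(z;\xi,v_j)=\overline{\rho_n}\;\partial\bar q_j\,\xi=O(\nu).
\]
Thus $\Lv_\rho(z;\xi')+|\partial h_k\,\xi'|\lesssim\nu$, which proves the claim.

Let $\mathfrak D_k$ be the sum of the moduli of the $N\times N$ minors of $\db\mathbf g_k$. The Cauchy--Binet formula gives $\nu^N\le\mathfrak D_k$. By Proposition \ref{strat} and induction,
\[
|h_k|^{N\Lambda^k}\lesssim\mathfrak D_0+\dots+\mathfrak D_{k-1}\quad\text{on }\Sigma.
\]
We take for $g_1,\dots,g_l$ all the $N$-tuples of components of $\mathbf g_0$, then those of $\mathbf g_1$, and so on up to $\mathbf g_{m-1}$, and we put $\Lambda'=N\Lambda^m$.
\end{proof}

\subsubsection{The cut-off functions}

We regard $\chi$ as a function of $x$ independent of $\eta$. We work on the product $\mathcal B$ of $\overline B$ with a closed ball containing $q(\overline B)$, and $\nabla^j$ denotes any real derivative of order $j$. The next Lemma applies the almost holomorphic extension of L. H\"ormander and J. Wermer (\cite{HW}) once for each $g_i$, at rapidly decreasing scales.

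\begin{lem}\label{cutoff}
Let $\kappa=(4\Lambda')^{-l}$ and let $M$ be a positive integer. For small $\varepsilon>0$ there are smooth functions $a_\varepsilon$ on $2B\times\C^{n-1}$, depending smoothly on $\varepsilon$, such that $a_\varepsilon(z,\eta)=\chi(z)$ for $z\notin\supp\db\chi$ and, on $\mathcal B$, for every $j\ge0$:
\begin{enumerate}
\item $|a_\varepsilon-\chi|\lesssim\varepsilon^\kappa$ and $|\nabla^ja_\varepsilon|\lesssim\varepsilon^{-j}$;
\item $|\nabla^j\db a_\varepsilon(x)|\lesssim\varepsilon^{M-j}$ if $\dist(x,\Sigma)\le\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $r=r_l=\varepsilon^\kappa$ and $r_{i-1}=r_i^{4\Lambda'}$, so that $r_0=\varepsilon$. Fix an integer $M'\ge(M+1)/\kappa$, and let
\[
\Sigma_i=\left\{x\in\mathcal B:\dist(x,\Sigma)\le r_i\text{ and }|D_j(x)|\le r_i\text{ for }1\le j\le i\right\},\qquad 0\le i\le l.
\]
We apply Lemma \ref{lift} at a nearest point of $\Sigma$. For small $\varepsilon$ it shows that $\Sigma_l=\emptyset$ and that $|g_i|\lesssim r_i^4$ on $\Sigma_{i-1}$. Hence
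\begin{equation}\label{good}
|D_i|>r_i\quad\text{and}\quad|g_i|<r_i^3/2\qquad\text{on }\Sigma_{i-1}\setminus\Sigma_i.
\end{equation}
Starting from $b_l=\chi$, we construct functions $b_i$ by descending induction so that, for all $j$,
\begin{equation}\label{ind}
|\nabla^jb_i|\lesssim r_i^{-j}\ \text{ on }\mathcal B,\qquad|\nabla^j\db b_i|\lesssim r^{M'}r_i^{-j-1}\ \text{ on }\Sigma_i.
\end{equation}

Suppose $b_i$ given, and write $g_i=(g^1,\dots,g^N)$. On $\{D_i\ne0\}$ let $Z_1,\dots,Z_N$ be the $(0,1)$-vector fields with $Z_\nu g^{\nu'}=\delta_{\nu\nu'}$. They commute, because their brackets are of type $(0,1)$ and annihilate $g_i$. Choose a smooth function $\psi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$, and set
\[
\vartheta=\left(1-\psi\left(\frac{|D_i|}{r_i}\right)\right)\psi\left(\frac{|g_i|}{r_i^3}\right),\qquad
b_{i-1}=b_i+\vartheta\sum_{1\le|\beta|\le M'}\frac{(-g_i)^\beta}{\beta!}Z^\beta b_i.
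\]
On $\supp\vartheta$ the derivatives of order $j$ of the coefficients of $Z_\nu$ are $O(r_i^{-1-j})$. On this set we therefore have
\[
|\nabla^jZ^\beta b_i|\lesssim r_i^{-2|\beta|-j},\qquad|\nabla^j(\vartheta g_i^\beta)|\lesssim r_i^{3|\beta|-3j}.
\]
For $\beta\neq0$, $Z^\beta b_i$ involves $b_i$ only through $\db b_i$, so the first bound gains a factor $r^{M'}$ on $\Sigma_i$. Consequently
\begin{equation}\label{incr}
|\nabla^j(b_{i-1}-b_i)|\lesssim r_i^{1-3j}\ \text{ on }\mathcal B,\qquad
|\nabla^j(b_{i-1}-b_i)|\lesssim r^{M'}r_i^{1-3j}\ \text{ on }\Sigma_i.
\end{equation}
As $r_{i-1}\le r_i^3$, this gives the first estimate of \eqref{ind} for $b_{i-1}$, and the second one on $\Sigma_{i-1}\cap\Sigma_i$.

Near a point of $\Sigma_{i-1}\setminus\Sigma_i$ we have $\vartheta=1$, by \eqref{good}. There the sum telescopes:
\[
\db b_{i-1}=\sum_\nu(Z_\nu b_{i-1})\,\db g^\nu=\sum_\nu\sum_{|\beta|=M'}\frac{(-g_i)^\beta}{\beta!}\left(Z^\beta Z_\nu b_i\right)\db g^\nu.
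\]
Thus $|\nabla^j\db b_{i-1}|\lesssim r_i^{M'-2-3j}\le r^{M'}r_{i-1}^{-j-1}$ at this point, and the induction is complete.

Take $a_\varepsilon=b_0$. The estimates follow from \eqref{ind} and \eqref{incr}. On an open set where $\db\chi=0$ all the corrections vanish.
\end{proof}

\subsection{A representation formula}

Let $z\in\overline\Omega\cap B$, $0<t\le t_0$ and $\delta=t+|\rho(z)|$. Consider the polydisc
\[
\Pi(z,t)=\Big\{z+(\lambda_n-t)e_n+\sum_{j<n}\lambda_jv_j(z):\ |\lambda_j|\le c\,\delta^{1/2}\ (j<n),\ |\lambda_n|\le c\,\delta\Big\}.
\]
On it, $\rho=\rho(z)-2t\re\rho_n(z)+O(c\delta+t^2)$. We choose $c$ and $t_0$ so small that $\Pi(z,t)\subset\Omega\cap2B$ and $-\rho\simeq\delta$ on $\Pi(z,t)$. For $F\in A^1(\Omega\cap2B)$, let $\mathcal M_tF(z)$ be the mean of $|F|$ over $\Pi(z,t)$. Then, uniformly in $t$,
\begin{equation}\label{mean}
\mathcal M_tF\lesssim t^{-n-1}\|F\|_{L^1},\qquad\|\mathcal M_tF\|_{L^p(\Omega\cap B)}\lesssim\|F\|_{L^p},\quad1\le p\le\infty.
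\end{equation}
The first estimate holds because $\Pi(z,t)$ has volume $\simeq\delta^{n+1}$. For the second, note that $\zeta\in\Pi(z,t)$ implies $\delta\simeq|\rho(\zeta)|$ and $|z-\zeta|^2+|\partial\rho(\zeta)(z-\zeta)|\lesssim|\rho(\zeta)|$. For fixed $\zeta$, this confines $z$ to a set of volume $\lesssim|\rho(\zeta)|^{n+1}$. Jensen's inequality and Fubini's Theorem then give the estimate.

Put $\sigma=s+n+1$ and $K=4(\sigma+n+3)$. For $\alpha\in\mathbb N^{n-1}$ with $|\alpha|\le K$, define
\[
F_\alpha(z,t)=\Bigg[\prod_{j<n}\left(\frac{\partial}{\partial\zeta_j}-q_j(z)\frac{\partial}{\partial\zeta_n}\right)^{\alpha_j}\left(\frac{\partial}{\partial\zeta_n}\right)^{K-|\alpha|}F(\zeta)\Bigg]_{\zeta=z-te_n}.
\]
A derivative in $z$ either falls on $F$ or replaces one tangential factor by a smooth multiple of $\partial/\partial\zeta_n$. Cauchy's inequalities on $\Pi(z,t)$ therefore give
\begin{equation}\label{cauchy}
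|\nabla_z^jF_\alpha|\lesssim\delta^{-K+|\alpha|/2-j}\,\mathcal M_tF.
\end{equation}
Let $1_j$ denote the $j$-th unit multi-index. Since $F$ is holomorphic,
\begin{equation}\label{dF}
\db_zF_\alpha=-\sum_{j<n}\alpha_jF_{\alpha-1_j}\,\db q_j.
\end{equation}
By Taylor's formula, for $z\in\Omega\cap B$,
\begin{equation}\label{taylor}
F(z)=F^\flat(z)+\frac1{(K-1)!}\int_0^{t_0}t^KF_0(z,t)\frac{dt}t,\qquad
F^\flat(z)=\sum_{j<K}\frac{t_0^j}{j!}\frac{\partial^jF}{\partial z_n^j}(z-t_0e_n).
\end{equation}

We now use Lemma \ref{cutoff} with $M=2K$ and $\varepsilon=t^{1/4}$, for $t_0$ small enough. Set
\[
c_\alpha(z,t)=\frac{\partial^{|\alpha|}a_\varepsilon}{\partial\eta^\alpha}(z,q(z)),\qquad
S_tF=\sum_{|\alpha|\le K}\frac{c_\alpha}{\alpha!}F_\alpha,\qquad I_tF=t^K\left(\chi F_0-S_tF\right).
\]
The functions $S_tF$ and $I_tF$ vanish outside $\supp\chi$ and $\supp\db\chi$ respectively. Extended by $0$, they are smooth on $\overline\Omega$. Define
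\[
R_0F=\frac1{(K-1)!}\int_0^{t_0}I_tF\,\frac{dt}t,\qquad
PF=F^\flat\db\chi+\frac1{(K-1)!}\int_0^{t_0}t^K\,\db S_tF\,\frac{dt}t.
\]
On compact subsets of $\Omega$, $t^KS_tF$ and its gradient are $O(t^{K-(K+1)/4})$, so we may differentiate under the integral sign. Then \eqref{taylor} gives
\begin{equation}\label{repr}
F\db\chi=\db R_0F+PF\quad\text{in }\Omega.
\end{equation}
In particular $PF=\db(\chi F-R_0F)$ is $\db$-closed.

\begin{lem}\label{smooth}
$\|PF\|_{\mathcal C^\sigma(\overline\Omega)}\lesssim\|F\|_{L^1}$.
\end{lem}

\begin{proof}
The term $F^\flat\db\chi$ involves $F$ only on a compact subset of $\Omega\cap2B$, so it satisfies the estimate.

By the chain rule, $\db c_\alpha=\sum_jc_{\alpha+1_j}\db q_j+E_\alpha$. Here $E_\alpha$ is a combination, with fixed smooth coefficients, of derivatives of order $|\alpha|$ of $\db a_\varepsilon$ at $(z,q(z))$. Together with \eqref{dF} this gives
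\begin{equation}\label{dS}
\db S_tF=\sum_{|\alpha|\le K}\frac{F_\alpha}{\alpha!}E_\alpha+\sum_{|\alpha|=K}\sum_{j<n}\frac{c_{\alpha+1_j}}{\alpha!}F_\alpha\,\db q_j.
\end{equation}
We estimate $t^K\nabla^j$ of each sum at $z\in\overline\Omega\cap\supp\chi$, using \eqref{cauchy} and Lemma \ref{cutoff}. We omit the common factor $\mathcal M_tF$.

In the second sum all $K$ derivatives of $F$ are tangential, and we get the bound
\[
t^K\varepsilon^{-K-1}t^{-K/2-j}=t^{(K-1)/4-j}.
\]
For the first sum there are two cases. If $\dist((z,q(z)),\Sigma)\le\varepsilon$, Lemma \ref{cutoff} (2) gives the bound
\[
t^K\varepsilon^{M-K}t^{-K-j}=t^{K/4-j}.
\]
Otherwise $\delta\ge|\rho(z)|\gtrsim\varepsilon$, because $\supp\chi$ is compact in $B$, and we get the bound
\[
t^K\varepsilon^{-2K-1-j}=t^{(2K-1-j)/4}.
\]
Thus, by \eqref{mean} and the choice of $K$, we have in all cases
\[
t^K|\nabla^j\db S_tF|\lesssim t^{K/4-j-n-2}\|F\|_{L^1}\lesssim t\|F\|_{L^1},\qquad j\le\sigma.
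\]
It remains to integrate against $dt/t$.
\end{proof}

\begin{lem}\label{kohn}
There is a linear operator $R_1$ such that $\db R_1F=PF$ and $\|R_1F\|_{\mathcal C^s(\overline\Omega)}\lesssim\|F\|_{L^1}$.
\end{lem}

\begin{proof}
By \cite{Kohn73}, on a smooth bounded pseudoconvex domain there is a bounded linear solution operator from the $\db$-closed $(0,1)$-forms of the Sobolev space $W^\sigma$ to $W^\sigma$. We apply it to $PF$, and use Lemma \ref{smooth} and the embedding $W^{s+n+1}(\Omega)\subset\mathcal C^s(\overline\Omega)$.
\end{proof}

\subsection{Proof of Theorems \ref{local} and \ref{dbar}}

Let $R=R_0+R_1$ and $\gamma=\kappa/4$. By \eqref{repr}, $\db RF=F\db\chi$. By Lemma \ref{kohn}, it suffices to prove the three properties for $R_0$.

We have $|c_0-\chi|\lesssim t^\gamma$ and $|\nabla^jc_\alpha|\lesssim t^{-(|\alpha|+j)/4}$. Since $\delta\geq t$, \eqref{cauchy} gives $t^K|\nabla^jF_\alpha|\lesssim t^{|\alpha|/2-j}\mathcal M_tF$. Hence
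\[
|I_tF|\lesssim t^\gamma\mathcal M_tF,\qquad|\nabla I_tF|\lesssim t^{\gamma-1}\mathcal M_tF.
\]
The first inequality and \eqref{mean} prove (1). For bounded $F$ the two inequalities give
\[
|R_0F(z)-R_0F(z')|\lesssim\|F\|_{L^\infty}\int_0^{t_0}t^\gamma\min\left(1,\frac{|z-z'|}t\right)\frac{dt}t\lesssim|z-z'|^\gamma\|F\|_{L^\infty},
\]
which proves (2).

For (3), recall that $R_0F$ vanishes outside $\supp\db\chi$. Let $s'=K+s$ and suppose that $F$ is $\mathcal C^{s'}$ near $z_0\in\supp\db\chi$. Then the functions $\nabla^jF_\alpha$, $j\le s$, are bounded near $z_0$ uniformly in $t$. So $|\nabla^jI_tF|\lesssim t^{K-(K+s)/4}$ there, and the integral defining $R_0F$ converges in $\mathcal C^s$. This proves Theorem \ref{local}.

For Theorem \ref{dbar}, use a partition of unity to write $\chi=\chi_0+\sum_{i\ge1}\chi_i$. Here $\chi_0\in\mathcal C_c^\infty(U)$ vanishes near $\partial\Omega$, and each other $\chi_i$ is supported in an admissible ball $B_i$ with $2B_i\subset U$. Apply Theorem \ref{local} to these $\chi_i$, and Kohn's theorem directly to $F\db\chi_0$.\qed

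\section{\L ojasiewicz inequalities for the Levi form on domains of finite type}\label{sec3}

In this Section we prove Proposition \ref{strat}. Put $\tau=2\Delta^n$ and $d=n\tau$. Let $\mathcal P_d$ be the space of real polynomials of degree at most $d$ in $x\in\C^n=\mathbb R^{2n}$. For a smooth real function $u$, let $j_zu\in\mathcal P_d$ be the Taylor polynomial of $x\mapsto u(z+x)$ at $0$. The facts on semi-algebraic sets that we use can be found in \cite[Chapters 2 and 3]{BCR}. There are three steps.

\medskip
\emph{First step: a compact semi-algebraic family of polynomials.}

\begin{lem}\label{family}
There is a compact semi-algebraic set $\mathcal K\subset\mathcal P_d$, containing $j_z\rho$ for all $z\in\partial\Omega$, such that every $Q\in\mathcal K$ satisfies:
\begin{enumerate}
\item[(a)] $Q(0)=0$ and $dQ(0)\ne0$;
\item[(b)] $\Lv_Q(x;\xi)\ge-C\left((|Q(x)|+|x|^{d-1})|\xi|^2+|\partial Q(x)\xi|\,|\xi|\right)$ for $|x|\le1$ and $\xi\in\C^n$;
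\item[(c)] $\ord(Q\circ\phi)\le\tau$ for every germ of holomorphic curve with $\phi(0)=0$ and $\phi'(0)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{levi} and Taylor's formula, the polynomials $j_z\rho$ satisfy (b) with a common constant $C$. For this $C$, condition (b) is closed, and it is semi-algebraic by the Tarski--Seidenberg Theorem. It is enough to show that (c) holds near the compact set $\{j_z\rho:z\in\partial\Omega\}$ in the hyperplane $\{Q(0)=0\}$. Indeed, we then cover this set by finitely many small closed balls of the hyperplane and intersect their union with the set defined by (b).

We follow J. D'Angelo's proof of the openness of finite type (\cite{DA}). Write
\[
Q=2\re p+\sum_{0<|\beta|\le d}p_\beta\bar x^\beta,
\]
with $p$ and $p_\beta$ holomorphic polynomials vanishing at $0$. Put $f_\beta=(p_\beta+x^\beta)/2$ and $g_\beta=(p_\beta-x^\beta)/2$, so that $Q=2\re p+|f|^2-|g|^2$. For a unitary matrix $T$, let $I=I(Q,T)$ be the ideal generated by $p$ and $f-Tg$ in the ring $\mathcal O_0$ of germs, and let $\mathfrak m$ be the maximal ideal. Note that $|Q|\lesssim|p|+|f-Tg|$ near $0$.

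Suppose $Q=j_z\rho$. Since $d\ge\Delta$, the definition of finite type shows that along any curve $\phi$ through $0$ some generator of $I$ vanishes to order at most $\Delta\ord\phi$. By \cite[Theorem 2.7]{DA}, this implies $\dim\mathcal O_0/I\le\ell$, where $\ell=\Delta^n$. Now the inequality $\dim\mathcal O_0/(I+\mathfrak m^{\ell+1})\le\ell$ is an open condition on $(Q,T)$, and it implies $\mathfrak m^\ell\subset I$ by Nakayama's Lemma. The unitary group is compact, so $\mathfrak m^\ell\subset I(Q,T)$ for all $T$ and all $Q$ near $\{j_z\rho\}$.

For such a $Q$, suppose $\ord(Q\circ\phi)>2\ell=\tau$. The pure terms give $\ord(p\circ\phi)>\ell$. The mixed terms show that the Taylor coefficients of orders $1,\dots,\ell$ of $f\circ\phi$ and of $g\circ\phi$ have the same Gram matrix. So $\ord((f-Tg)\circ\phi)>\ell$ for some unitary $T$. As $\mathfrak m^\ell\subset I(Q,T)$, this forces $\phi'(0)=0$.
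\end{proof}

\emph{Second step: derivatives of the Levi form along a vector field.} The next Lemma is a finite order version of a theorem of \cite{DF78}. Bounds of this kind are the subject of Bloom's conjecture, proved in $\C^3$ by X. Huang and W. Yin (\cite{HY}). We combine the lifting to a free nilpotent group of L. Rothschild and E. M. Stein (\cite{RS}) with the use of analytic discs and Hopf's Lemma, as in the work of E. Bedford and J. E. Forn\ae ss (\cite{BF}).

\begin{lem}\label{word}
Let $Q\in\mathcal K$. Let $L=X+iY$, with $X$ and $Y$ real, be a smooth $(1,0)$-vector field near $0$ such that $LQ\equiv0$ and $L(0)\ne0$. Put $\lambda=\Lv_Q(\cdot\,;L)$. Then $W\lambda(0)\ne0$ for some word $W$ in $X$ and $Y$, possibly empty, of length at most $\tau-2$.
\end{lem}

\begin{proof}
Suppose the contrary. Let $G$ be the simply connected group whose Lie algebra $\mathfrak g$ is free nilpotent of step $\tau$ on two generators $\tilde X,\tilde Y$. We view these as left invariant fields, put $\tilde L=\tilde X+i\tilde Y$, and denote the identity by $o$. Polynomials on $G$ are graded by the natural dilations. We write $O(k)$ for a function whose Taylor series at $o$ has only terms of weight at least $k$.

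For $k\le\tau$, the words $\tilde W$ of length $k$ in $\tilde X,\tilde Y$ form a basis of the part of degree $k$ of the enveloping algebra. This part is dual to the polynomials of weight $k$ under $(\tilde W,p)\mapsto\tilde Wp(o)$ (\cite[Chapter 1]{FS}). So, for each $f$ smooth near $0\in\C^n$, there is a unique polynomial $\hat f$ on $G$, of weighted degree at most $\tau$, with
\[
\tilde W\hat f(o)=Wf(0)\quad\text{for all words of length at most }\tau.
\]
The map $f\mapsto\hat f$ commutes with conjugation, and by Leibniz's rule it is multiplicative modulo $O(\tau+1)$. Also $\widehat{Xf}=\tilde X\hat f+O(\tau)$, and likewise for $Y$.

Let $\Psi=(\hat x_1,\dots,\hat x_n):G\to\C^n$. Then $\Psi(o)=0$, and Taylor's formula gives $f\circ\Psi=\hat f+O(\tau+1)$ for every smooth $f$. In particular $\tilde L\Psi=(Lx)\circ\Psi+O(\tau)$. We have $\hat Q=0$ and, by assumption, $\hat\lambda=O(\tau-1)$. Therefore
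\begin{equation}\label{onG}
Q\circ\Psi=O(\tau+1),\qquad\Lv_Q(\Psi;\tilde L\Psi)=O(\tau-1)\qquad\text{on }G.
\end{equation}
The polynomial $(\tilde X-i\tilde Y)\Psi$ has weighted degree at most $\tau-1$. It is $O(\tau)$ because $\bar Lx=0$, so it vanishes identically.

It follows that the holomorphic extension of $\Psi$ to the complexified group descends to a holomorphic polynomial map on
\[
E=G_\C/\exp\big(\C(\tilde X-i\tilde Y)\big).
\]
The exponential identifies $E$ with the graded vector space $\C\tilde L\oplus[\mathfrak g_\C,\mathfrak g_\C]$. The natural map $G\to E$ is injective and commutes with left translations and real dilations. Its differential at $o$ is $\mathfrak g\to\mathfrak g_\C/\C(\tilde X-i\tilde Y)$, which is injective and whose image spans over $\C$. Thus $G$ is a generic submanifold of $E$, with $T^{1,0}G=\C\tilde L$. It is minimal, since $\tilde X$ and $\tilde Y$ generate $\mathfrak g$.

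The curve $\phi(\zeta)=\Psi(\exp\zeta\tilde L)$ has $\phi'(0)=(Lx)(0)\ne0$. By (c), the polynomial $Q\circ\Psi$ on $E$ has a nonzero homogeneous component of weight at most $\tau$. Let $u\not\equiv0$ be its component of lowest weight $w\le\tau$.

Let $\Psi_\epsilon$ be the composition of $\Psi$ with the dilation of ratio $\epsilon$. Then $\epsilon^{-w}Q\circ\Psi_\epsilon\to u$ and $\Psi_\epsilon=O(\epsilon)$, locally uniformly with all derivatives. By (b), the Levi form of $Q\circ\Psi_\epsilon$ is locally bounded below by $-C(\epsilon^{w+1}+\epsilon^{d+1})$. Hence $u$ is plurisubharmonic on $E$.

Taking the components of weights $w$ and $w-2$ in \eqref{onG}, we get $u=0$ and $\Lv_u(\cdot\,;\tilde L)=0$ on $G$. By the Cauchy--Schwarz inequality, $\tilde L$ is in the kernel of $\Lv_u$ along $G$. Let $\theta$ be the pull-back of $d^cu$ to $G$. Then $\theta(\tilde X)=\theta(\tilde Y)=0$, and the contractions of $d\theta$ with $\tilde X$ and $\tilde Y$ vanish. By Cartan's formula, $\theta$ annihilates all iterated brackets of $\tilde X$ and $\tilde Y$, so $\theta=0$. As $G$ is generic and $u|_G=0$, this means that $du=0$ at every point of $G$.

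Let $A$ be an analytic disc in $E$, of class $\mathcal C^1$ up to the boundary, with boundary in $G$. The subharmonic function $u\circ A$ vanishes on the unit circle together with its normal derivative. By Hopf's Lemma it is identically zero. By A. Tumanov's theorem, the discs of this kind attached to a minimal generic submanifold fill a set with nonempty interior (\cite{Tum}, \cite[Chapter VIII]{BER}). So the polynomial $u$ is zero, a contradiction.
\end{proof}

\emph{Third step: proof of Proposition \ref{strat}.} We use a variant of D. Zaitsev's towers (\cite{Zai}), which simplify D. Catlin's boundary systems (\cite{Cat1}). Here they are applied on the whole set $\mathcal K$.

For $1\le k\le n-1$, choose a vector $y_k\in\C^n$, an integer $t_k\in[2,\tau]$ and, if $t_k\ge3$, a word $W_k$ of length $t_k-3$ in two letters. Given $Q\in\mathcal K$, put $\omega_0=\partial Q$ and define $(1,0)$-forms near $0$ inductively. Let $L_k$ be the orthogonal projection of the constant field $y_k$ on $\bigcap_{i<k}\ker\omega_i$, and set
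\[
\omega_k=\Lv_Q(\cdot\,;\cdot\,,L_k)\quad\text{if }t_k=2,\qquad
\omega_k=\partial\varphi_k,\quad\varphi_k=W_k(\re L_k,\im L_k)\,\Lv_Q(\cdot\,;L_k)\quad\text{if }t_k\ge3.
\]
We call the data $(y_k,t_k,W_k)$ a \emph{tower at} $Q$ if $\omega_k(L_k)(0)\ne0$ at each stage. The forms $\omega_0(0),\dots,\omega_{n-1}(0)$ are then linearly independent. We need two properties of towers.

(i) By Lemma \ref{word}, a tower built up to any stage can be completed: take $y_k\neq0$ in the common kernel at $0$ of the preceding forms. In particular towers exist. Call a tower \emph{minimal} if $(t_1,\dots,t_{n-1})$ is lexicographically least, and denote this least value by $\mathbf t(Q)$. For a minimal tower, $\varphi_k(0)=0$ whenever $t_k\ge3$. Otherwise we could lower $t_k$ by one, deleting the outermost letter of $W_k$ if $t_k>3$, and then complete the tower.

(ii) Fix a tower at $Q$. By induction, the value of $\omega_k$ or of $\varphi_k$ at a point is a rational expression in the derivatives of $Q$ at that point, of order at most $2+k(\tau-2)\le d$. So the same data form a tower at all nearby elements of $\mathcal K$. Moreover there are real rational functions $\Phi_k$ on $\mathcal P_d$, regular at $Q$, with the following property. If the construction is made with any smooth $u$ such that $j_0u=Q$, then $\varphi_k(x)=\Phi_k(j_xu)$ near $0$, and the forms $\omega_k(0)$ are the same as for $Q$.

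Let $\mathcal K'\subset\mathcal P_{d+1}$ consist of the $Q'$ with $j_0Q'\in\mathcal K$ whose coefficients of degree $d+1$ are bounded by a fixed constant. We choose this constant so that $\mathcal K'$ contains the Taylor polynomials of degree $d+1$ of $\rho$ at all boundary points. The set $\mathcal K'$ is compact and semi-algebraic.

We define real algebraic sets $V_0=\mathcal P_d\supset V_1\supset\cdots$ as follows. Given $V_k$, let $H_k$ be a finite system of generators of the ideal of all real polynomials vanishing on $V_k$. We take $H_0=0$, and $H_k=1$ if $V_k=\emptyset$. For $Q'\in\mathcal K'$ put
\[
m_k(Q')=\min\left\{\Lv_{Q'}(0;\xi)+\big|\partial_x[H_k(j_xQ')]_{x=0}\,\xi\big|\ :\ \partial Q'(0)\xi=0,\ |\xi|=1\right\}.
\]
This function is continuous and semi-algebraic. It is nonnegative, because (b) makes $\Lv_{Q'}(0;\cdot)$ semi-positive on $\ker\partial Q'(0)$. Let
\[
Y_k=\left\{j_0Q':\ Q'\in\mathcal K',\ j_0Q'\in V_k,\ m_k(Q')=0\right\}\subset V_k\cap\mathcal K,
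\]
and let $V_{k+1}$ be the Zariski closure of this semi-algebraic set. Then $\dim V_{k+1}=\dim Y_k$.

We claim that $\dim Y_k<\dim V_k$ when $V_k\ne\emptyset$. If not, $Y_k$ contains a nonempty open subset $O$ of the set of nonsingular points of $V_k$ of top dimension. At these points the differentials of the components of $H_k$ span the conormal space of $V_k$. Choose $Q\in O$ with $\mathbf t(Q)$ least, and a minimal tower at $Q$. By (ii) it is a tower at the nearby points of $O$, and it is minimal there by the choice of $Q$. By (i), each $\Phi_i$ with $t_i\ge3$ vanishes on $O$ near $Q$. So $d\Phi_i(Q)$ is a linear combination of the components of $dH_k(Q)$.

Since $Q\in Y_k$, there are $Q'\in\mathcal K'$ with $j_0Q'=Q$ and a unit vector $\xi$ realizing $m_k(Q')=0$. We have $\omega_0(0)\xi=0$. If $t_i=2$, then $\omega_i(0)\xi=0$ by the Cauchy--Schwarz inequality. If $t_i\ge3$, then
\[
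\omega_i(0)\xi=\partial_x[\Phi_i(j_xQ')]_{x=0}\,\xi=0
\]
by the chain rule. The $n$ forms $\omega_i(0)$ are independent, so $\xi=0$. This contradiction proves the claim.

Hence $V_m=\emptyset$ for some $m$. On $\mathcal K'$, the function $H_{k+1}(j_0Q')$ vanishes wherever $|H_k(j_0Q')|+m_k(Q')$ does. \L ojasiewicz's inequality for continuous semi-algebraic functions on a compact semi-algebraic set (\cite[Corollary 2.6.7]{BCR}) gives an integer $\Lambda$ such that
\[
|H_{k+1}(j_0Q')|^\Lambda\lesssim|H_k(j_0Q')|+m_k(Q'),\qquad Q'\in\mathcal K',\quad0\le k<m.
\]
Put $h_k(z)=H_k(j_z\rho)$. If $Q'$ is the Taylor polynomial of degree $d+1$ of $\rho$ at $z\in\partial\Omega$, then $m_k(Q')=\mu(h_k)(z)$. This proves Proposition \ref{strat}.\qed

\section{Mergelyan approximation for domains of finite type}

We now prove Theorem \ref{main}. Let $\mathcal X$ be $A(\Omega)$ or $A^p(\Omega)$, $1\le p<\infty$. We first approximate by functions with a few derivatives up to the boundary, and then by functions holomorphic across it.

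\subsection{Approximation by functions differentiable up to the boundary}\label{sec41}

Cover $\partial\Omega$ by open sets $O_1,\dots,O_J$ such that $O_i\Subset B_i$, where $B_i$ is an admissible ball with vector $e^{(i)}$. Choose $\chi_i\in\mathcal C_c^\infty(B_i)$ equal to $1$ on $O_i$. Put $s_J=n+2$. For $i=J,\dots,1$, let $R^{(i)}$ and $s_{i-1}=s_i'$ be the operator and the integer given by Theorem \ref{local} for $\chi_i$ and $s_i$.

Let $f_0=f\in\mathcal X$. We construct $f_i\in\mathcal X$, as close to $f_{i-1}$ as we wish, which is $\mathcal C^{s_i}$ on $\overline\Omega\cap(O_1\cup\dots\cup O_i)$. For small $t>0$, translation by $-te^{(i)}$ maps $\overline\Omega\cap\overline{2B_i}$ into $\Omega$. Set
\[
F=f_{i-1}(\cdot-te^{(i)})-f_{i-1}\ \text{ on }\Omega\cap2B_i,\qquad f_i=f_{i-1}+\chi_iF-R^{(i)}F.
\]
The function $f_i$ is holomorphic in $\Omega$. As $t\to0$, $F$ tends to $0$ uniformly if $\mathcal X=A(\Omega)$, and in $L^p$ if $\mathcal X=A^p(\Omega)$. By (1) and (2) of Theorem \ref{local}, $f_i$ belongs to $\mathcal X$ and tends to $f_{i-1}$.

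We check the regularity. On $\overline\Omega\cap O_i$, the function $f_{i-1}+\chi_iF$ is the translate of $f_{i-1}$, so it is smooth. There $R^{(i)}F$ is $\mathcal C^{s_i}$, because $O_i$ does not meet $\supp\db\chi_i$. Near a point of $\overline\Omega\cap O_j$ with $j<i$, the function $f_{i-1}$ is $\mathcal C^{s_{i-1}}$, and so is $F$ if the point lies in $B_i$. By (3) of Theorem \ref{local}, $f_i$ is $\mathcal C^{s_i}$ there as well.

After $J$ steps we have approximated $f$ in $\mathcal X$ by a holomorphic function $f_J\in\mathcal C^{n+2}(\overline\Omega)$.

If $f\in H^\infty(\Omega)$, we make this construction in $A^1(\Omega)$. At each step $\|F\|_{L^\infty}\le2\|f_{i-1}\|_{L^\infty}$. So $\|f_J\|_{L^\infty}\le C\|f\|_{L^\infty}$, with $C$ independent of the translations.

\subsection{Approximation across the boundary}

All three assertions of Theorem \ref{main} will follow from Section \ref{sec41} once we show that a holomorphic function $f\in\mathcal C^{n+2}(\overline\Omega)$ is a uniform limit of elements of $\mathcal O(\overline\Omega)$. This last step is classical (compare \cite{Sib,Cho}), and we include the argument.

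By Catlin's theorem (\cite{Cat2}), for every $M>0$ there is $\lambda\in\mathcal C^\infty(\overline\Omega)$ with $0\le\lambda\le1$ and $\Lv_\lambda(z;\xi)\ge2M|\xi|^2$ for $z\in\partial\Omega$. Extend $\lambda$ smoothly. In a neighborhood $U$ of $\partial\Omega$ we have $-1\le\lambda\le2$ and $\Lv_\lambda(z;\xi)\ge M|\xi|^2$. For small $\epsilon>0$ put
\[
\rho_\epsilon=\rho-\epsilon(8-e^\lambda),\qquad\Omega_\epsilon=\Omega\cup\{z\in U:\rho_\epsilon(z)<0\}.
\]
This is a smooth bounded domain whose boundary is at distance $\simeq\epsilon$ from $\Omega$. A complex tangent vector $\xi$ to $\partial\Omega_\epsilon$ satisfies $\partial\rho\,\xi=-\epsilon e^\lambda\partial\lambda\,\xi$. So \eqref{levi} gives
\[
\epsilon^{-1}\Lv_{\rho_\epsilon}(z;\xi)\ge e^\lambda\left(M|\xi|^2+|\partial\lambda\,\xi|^2-C|\partial\lambda\,\xi|\,|\xi|\right)-8C|\xi|^2.
\]
We fix $M$ so large that the right-hand side is nonnegative. Then $\Omega_\epsilon$ is pseudoconvex.

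Extend $f$ to a function of class $\mathcal C^{n+2}$ on $\C^n$. Then $|\db f|\lesssim\epsilon^{n+1}$ on $\Omega_\epsilon$. By H\"ormander's theorem (\cite{Hor}) there is $v_\epsilon$ with $\db v_\epsilon=\db f$ in $\Omega_\epsilon$ and $\|v_\epsilon\|_{L^2(\Omega_\epsilon)}\lesssim\epsilon^{n+1}$. The interior estimate for $\db$ on balls of radius $\simeq\epsilon$ (\cite{HW}) gives
\[
\sup_{\overline\Omega}|v_\epsilon|\lesssim\epsilon^{-n}\|v_\epsilon\|_{L^2(\Omega_\epsilon)}+\epsilon\sup_{\Omega_\epsilon}|\db f|\lesssim\epsilon.
\]
Thus $f-v_\epsilon\in\mathcal O(\overline\Omega)$ converges to $f$ uniformly on $\overline\Omega$. Theorem \ref{main} is proved.\qed

\section{Remarks}

By Theorem \ref{dbar} and Ascoli's Theorem, the operator $f\mapsto\chi f+A(\Omega)$ from $A(\Omega)$ to $\mathcal C(\overline\Omega)/A(\Omega)$ is compact for smooth $\chi$, and hence for every $\chi\in\mathcal C(\overline\Omega)$. In particular, on every domain of finite type, $A(\Omega)$ is tight in the sense of B. Cole and T. Gamelin (\cite{CG}). This includes the domains of \cite{Du}.

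Proposition \ref{strat} also implies that Kohn's algorithm of subelliptic multipliers for $(0,1)$-forms, with real radicals in the ring of $\mathcal C^\infty$ germs (\cite{Kohn79}), terminates at every point of $\partial\Omega$. Indeed, $\mu(h_k)^{n-1}$ is dominated by the maximal minors of the matrix formed by the Levi matrix and the complex tangential gradients of the components of $h_k$. By induction these components belong to Kohn's $k$-th ideal, and $h_m=1$. Kohn proved termination for real analytic boundaries, using \cite{DF78}.

The exponent $\gamma$ given by our proof is very small, and we have not tried to estimate it.

\end{document}
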